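# The Brjuno condition is optimal for polynomial vector fields in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is an integer $d$ such that, for every non-Brjuno number $\alpha>0$, some polynomial vector field of degree at most $d$ with linear part $x\partial_x-\alpha y\partial_y$ is not orbitally linearizable. In fact almost every such field is not. This is the algebraic counterpart of the theorem of Pérez-Marco and Yoccoz on analytic germs. The proof constructs an algebraic foliation in which a saddle-node plays the role that the critical point plays for a quadratic polynomial.

## 1. Introduction

An irrational number $\alpha>0$ with convergents $p_n/q_n$ is a *Brjuno number* if $\sum q_n^{-1}\log q_{n+1}<\infty$. The other positive irrationals are *non-Brjuno*.

A *saddle of ratio $\alpha$* is a germ of holomorphic vector field vanishing at $0\in\mathbb C^2$ with linear part $L_\alpha=x\partial_x-\alpha y\partial_y$. We call it *linearizable* if its foliation is analytically equivalent to that of $L_\alpha$. Let $\mathcal P_n(\alpha)$ be the affine space of polynomial saddles of ratio $\alpha$ and degree at most $n$.

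### Previous results

Brjuno [Br] proved that every saddle with Brjuno ratio is linearizable. Yoccoz [Y] proved that the condition is optimal for germs of diffeomorphisms of $(\mathbb C,0)$, and even for the quadratic polynomial. Optimality for all one-variable polynomials has recently been obtained in [BCR, DLZ].

Pérez-Marco and Yoccoz [PY] realized Yoccoz's germs as holonomies of saddles. So every non-Brjuno number is the ratio of a non-linearizable *analytic* saddle. Their construction is transcendental and gives only a germ.

Whether this phenomenon occurs for polynomial equations is an instance of Teyssier's *glocal problem* [T]: which local dynamics are traces of algebraic ones? No general algebraization theorem can settle it, since non-algebraizable singularities exist and are generic among resonant saddles [GT, T].

Pérez-Marco [PM], following Ilyashenko [Il], proved that in a polynomial family with fixed linear part either all members are linearizable or almost none is. To my knowledge, the second alternative was known for $\mathcal P_n(\alpha)$ only under Liouville-type hypotheses stronger than the failure of Brjuno's condition. See [Il], and [CMR] for quadratic systems.

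### New results

**Theorem A.** *There is an integer $d$ such that, for every non-Brjuno $\alpha$ and every $n\ge d$, the linearizable elements of $\mathcal P_n(\alpha)$ form a pluripolar set.*

Thus an irrational $\alpha>0$ is a Brjuno number if and only if every element of $\mathcal P_d(\alpha)$ is linearizable. For non-Brjuno $\alpha$, Lebesgue-almost every element of $\mathcal P_n(\alpha)$ with real coefficients is non-linearizable. The proof gives no explicit value of $d$.

Theorem A is deduced from an analogue of Yoccoz's theorem on the quadratic family.

**Theorem B.** *There is a pencil of polynomial vector fields $X_\xi$, $|\xi|<\xi_0$, with a singular point whose ratio $\alpha(\xi)$ is holomorphic and takes every value near $1$, with the following property. Whenever $\alpha(\xi)$ is real and irrational, this point is linearizable if and only if $\alpha(\xi)$ is a Brjuno number.*

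### Method and tools

Yoccoz passes from germs to polynomials through the stability of quadratic-like maps. A holonomy has no critical point, so it is never quadratic-like. However, the passage near a saddle-node is an exponential map. It has one asymptotic value, and it survives any small perturbation that fixes a 1-jet.

We construct a rational foliation in which the holonomy of a saddle extends to a dynamical system with this single singular value. Fatou's argument then makes the logarithm of the linearization radius harmonic in the parameters, as in [Y] and [BC]. Harnack's inequality shows that linearizability would be stable under perturbation. The pencil argument of [Il, PM] shows that it cannot be.

We use the following known results.

* **(K1)** For every non-Brjuno $\alpha$ there is a non-linearizable analytic saddle of ratio $\alpha$ [Y, PY].
* **(K2)** A saddle of ratio $\alpha>0$ is linearizable if and only if the holonomy of a separatrix is linearizable [MM].
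* **(K3)** Suppose a singular point has eigenvalues $\mu_1\neq0$ and $\mu_2$ with $\Re(\mu_2/\mu_1)\le0$. Then there is a unique smooth invariant curve tangent to the $\mu_1$-eigenline, and it depends holomorphically on the field (Briot–Bouquet; see [IY, §7]).
* **(K4)** A polynomial of degree $n$ that is bounded by $1$ on a given non-pluripolar compact set is bounded by $C^n$ on any given ball (Bernstein–Walsh; see [Kl]).
* **(K5)** In a globally subanalytic family of functions of one real variable, the number of intervals of monotonicity is bounded [DM].

## 2. The dichotomy

This is the orbital version of the dichotomy of [Il, PM].

**Lemma 1.** *Let $X_t$, $t\in\mathbb C^m$, be an affine family of saddles of the same irrational ratio $\alpha>0$. Either the linearizable ones form a pluripolar set, or all are linearizable, by coordinates that locally depend holomorphically on $t$.*

*Proof.* The operator $L_\alpha-(1-\alpha)$ multiplies $x^iy^j$ by $(i-1)-\alpha(j-1)$. Hence the equation
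$$XF=(\operatorname{div}X)\,F \tag{1}$$
has a unique formal solution $F=xy+\cdots$. Equation (1) says that $\omega/F$ is closed, where $\omega=i_X(dx\wedge dy)$.

If $X$ is linearizable, then $F$ converges by uniqueness. Conversely, if $F$ converges, the Morse lemma gives coordinates in which $F=xy$. Then $\omega/F=\alpha\,dx/x+dy/y+d\varphi$ with $\varphi$ holomorphic, and $(x,ye^\varphi)$ linearizes the foliation.

The coefficient $F_{ij}(t)$ is a polynomial of degree at most $i+j$. The set where $F$ converges is the union over $n$ of the compact sets
$$\{|t|\le n,\ |F_{ij}(t)|\le n^{i+j}\text{ for all }i,j\}.$$
If one of these is not pluripolar, (K4) shows that $F$ is holomorphic near $\mathbb C^m\times\{0\}$. ∎

## 3. Systems with one singular value

Let $V\subset\mathbb C$ be a disc of radius at most $1$, and let $z_0\ne v$ be points of $V$. Let $\mathcal Q$ be a Riemann surface with two locally injective holomorphic maps $g,\mathrm{pr}:\mathcal Q\to V$. Write $z\to x$, and call $x$ a *successor* of $z$, if $(z,x)=(g(q),\mathrm{pr}(q))$ for some $q$.

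In the basic example, $\mathrm{pr}$ is the universal covering of $V\setminus\{v\}$ and $g$ is injective. We need slightly more generality.

Call $q$ *good* if $x=\mathrm{pr}(q)\neq z_0$ and $\mathrm{pr}$ has a holomorphic section through $q$ over every simply connected domain $\Omega$ with
$$x\in\Omega\subset (V\setminus\{v\})\cap D(x,|x-z_0|/10).$$
The data form a *system* if the following hold.

* **(S1)** There is a holomorphic germ $f$ fixing $z_0$ such that every $z$ near $z_0$ has $f(z)$ as its only successor.
* **(S2)** Of any two distinct successors of a point, one is the only successor of the other.
* **(S3)** If $z\to x\to x'$ and $x\ne z_0$, then $z=g(q)$ for some good $q$.

Put $\lambda=f'(z_0)$. In this section we assume $0<|\lambda|<1$. Let $\psi(u)=z_0+\sum_{n\ge1}\psi_nu^n$, with $\psi_1=1$, solve $\psi(\lambda u)=f(\psi(u))$. Let $R$ be its radius of convergence.

Fix a small $\rho$ and put $\Delta^*=\psi(\{0<|u|<\rho\})$. Let $\mathcal B$ be the set of points from which some chain of successors reaches $\Delta^*$.

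Every maximal chain from a point $z\in\mathcal B$ enters $\Delta^*$, and the class of its $u$-coordinates in $\mathcal E=\mathbb C^*/\lambda^{\mathbb Z}$ depends only on $z$. Indeed, this holds on $\Delta^*$ by (S1). If it holds for one successor of $z$, then by (S2) it holds for all of them with the same class, and hence for $z$.

Call this class $\kappa(z)$. The set $\mathcal B$ is open, and $\kappa:\mathcal B\to\mathcal E$ is a local biholomorphism.

**Lemma 2.** *We have $v\in\mathcal B$, and $\kappa(v)$ has a representative of modulus $R$. Moreover $|\psi_n|\le2R^{-n}$ for all $n\ge1$. In particular $R\le2$.*

*Proof.* Let $\mathcal S=\{\kappa(v)\}$ if $v\in\mathcal B$, and $\mathcal S=\emptyset$ otherwise. We first show that $\kappa$ is a covering over $\mathcal E\setminus\mathcal S$.

Fix $e\notin\mathcal S$, and let $D_r$ be the disc of radius $r$ in a chart centered at $e$. Put $\Delta'=\psi(\{|u|<\rho/2\})$. Choose $r_1$ so small that $D_{r_1}$ misses $\mathcal S$ and the following holds: through each $x\in\kappa^{-1}(e)\cap\Delta'$ there is a section of $\kappa$ over $D_{r_1}$ with image in $D(x,|x-z_0|/10)$. Choose $c>0$ with $D(z_0,10c)\subset\Delta'$.

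Let $z\in\kappa^{-1}(e)\setminus\Delta'$. By (S3) there is a chain $z=x_n\to\dots\to x_0$, given by good points of $\mathcal Q$, in which only $x_0$ lies in $\Delta'$. Its points are distinct, because every infinite chain from $z$ converges to $z_0$. Pulling back the section through $x_0$ gives a section $\sigma_1$ through $x_1$ over $D_{r_1}$.

Suppose $\sigma_j$ is a section through $x_j$ over $D_{r_j}$, and let $A_j$ be the area of its image. The Cauchy–Schwarz inequality, applied to its Taylor series, gives
$$|\sigma_j(u)-x_j|^2\le\frac{A_j}{\pi}\log\frac1{1-|u/r_j|^2}.$$
Put
$$r_{j+1}=r_j\bigl(1-e^{-\pi c^2/A_j}\bigr)^{1/2}\ \ge\ r_j\,e^{-A_j/(2\pi c^2)}.$$
Then $\sigma_j(D_{r_{j+1}})$ is a simply connected subdomain of $D(x_j,c)$ that avoids $v$. By goodness, we can pull back to a section $\sigma_{j+1}$ through $x_{j+1}$ over $D_{r_{j+1}}$.

Sections through distinct points over concentric discs have disjoint images. Hence $\sum A_j\le\pi$, and $r_n\ge r_1\exp(-1/(2c^2))$. This bound does not depend on $z$, which proves the covering property.

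Let $\widetilde{\mathcal S}\subset\mathbb C^*$ be the preimage of $\mathcal S$. The germ $\psi$ now continues along every path in $\mathbb C^*\setminus\widetilde{\mathcal S}$, with values in $V$. Therefore $|\psi-z_0|\le2$ on the disc of convergence, which gives the coefficient bounds. The circle of convergence contains a singular point, and this point must belong to $\widetilde{\mathcal S}$. ∎

A family of systems on a fixed $V$ is *holomorphic* if $z_0$, $v$ and $f$ depend holomorphically on the parameter $t$, and each relation $z_1\to x_1$ at a parameter $t_1$ extends to relations $z\to x(t,z)$, with $x(t,z)$ holomorphic near $(t_1,z_1)$.

**Lemma 3.** *Consider a holomorphic family over $|t|<t_0$ with constant multiplier $\lambda$, where $0<|\lambda|<1$. If $R(t)\ge r$ for all $t$ near $0$, then $R(t)\ge r^3/4$ for $|t|\le t_0/2$.*

*Proof.* By Lemma 2,
$$U(t):=\log\frac2{R(t)}=\log2+\sup_{n\ge1}\frac1n\log\frac{|\psi_n(t)|}2\ \ge0 .$$
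This is a locally bounded supremum of subharmonic functions. So its upper semicontinuous regularization $U^*$ is subharmonic.

A finite chain from $v$ to $\Delta^*$ persists under small changes of $t$. Hence $\kappa_t(v(t))$ locally has a holomorphic representative $u_*(t)\neq0$. By Lemma 2, the subharmonic function $U^*+\log|u_*|$ takes values in the discrete set $\log 2+\mathbb Z\log|\lambda|$. By upper semicontinuity each point is a local maximum, so this function is locally constant.

Thus $U^*$ is harmonic and non-negative, and $U^*(0)\le\log(2/r)$. Harnack's inequality gives $U\le3\log(2/r)$ on $|t|\le t_0/2$. ∎

The essential point is that this bound does not depend on $\lambda$.

## 4. An algebraic foliation carrying a system

### 4.1. The construction

For $\Re W>0$, put $\varrho=W^2/4-1$ and
$$I(W)=\varrho\int_{-1}^1\sqrt{1-\tau^2}\,\sqrt{2+\varrho(1-\tau^2)}\;d\tau .$$
Since $\varrho\notin(-\infty,-1]$, the second square root can be taken with positive real part. So $I$ is holomorphic, and its only zero is a simple zero at $W=2$. Replacing that root by $\sqrt{\varrho(1-\tau^2)}$ changes the integrand by at most $2|\varrho|^{-1/2}$. Hence $I=W^3/6+O(|W|)$ at infinity.

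Consider
$$A_*(W)=\frac12-\frac{W(W-2)^2}{12\,I(W)}.$$
It satisfies $A_*(2)=\frac12$, and $WA_*\to2$ at infinity. On the line $\Re W=1$, the real part of $(\frac12-A_*)I$ is $|W|^2/12$.

The map $W\mapsto1/(W+1)$ sends $\{\Re W\ge1\}\cup\{\infty\}$ onto a closed disc. On this set, $(W+1)A_*$ is therefore a uniform limit of polynomials in $1/(W+1)$. So we can fix $\xi_0>0$ and a polynomial $A_0$ in $1/(W+1)$, with no constant term and with $A_0(2)=\frac12$, such that for $|\xi|\le\xi_0$ the function $A=A_0+\xi/(W+1)$ satisfies
$$\Re k\ge\tfrac74\quad\text{for }k:=\lim_{W\to\infty}WA(W),\qquad \Re J>0\text{ on }\Re W=1\quad\text{for }J:=(\tfrac12-A)I. \tag{2}$$
Note that $J'(2)=-\xi I'(2)/3$.

Let $\varepsilon>0$ be small. On $\mathbb C^3$, with coordinates $(a,b,Z)$, put $Y=ab-Z$ and
$$S=\{4ZY=\varepsilon^4\}.$$
This is a smooth rational surface and a double cover of the $(a,b)$-plane.

Call the segment $[-\varepsilon^2,\varepsilon^2]$ the *cut*. If $ab$ is not in the cut, exactly one of $Y,Z$ has modulus less than $\varepsilon^2/2$. Its value $m(ab)$ is holomorphic in $ab$ and is $O(\varepsilon^4/|ab|)$. It tends to $\mp i\varepsilon^2/2$ when $ab\to0$ with $\pm\Im(ab)>0$. The *first sheet* is $\{Y=m\}$ and the *second sheet* is $\{Z=m\}$.

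Our foliation of $S$ is defined by
$$\omega=d\Bigl(a+b-Z+\frac{aZ}4\Bigr)-\Bigl(\frac Z2+AY\Bigr)da+\eta,\qquad A=A\Bigl(\frac{a+b}\varepsilon\Bigr). \tag{3}$$
Here $\eta$ is a holomorphic 1-form on the ball $\mathbb B\subset\mathbb C^3$ of radius $100$, with sup norm at most $C_0\varepsilon^4$. Equivalently,
$$\omega=\omega_0+d\bigl((1-\tfrac a4)Y\bigr)+(\tfrac12-A)Y\,da+\eta,\qquad \omega_0=(1-b)\,da+(1-\tfrac a2)^2db. \tag{4}$$

The form $\omega_0$ has a saddle-node at $(2,1)$. Call $\omega$ *admissible* if $(\omega-\omega_0)|_S$ has zero 1-jet at the point $p_*$ of the first sheet above $(2,1)$.

There is a unique form $\eta$ in the variables $a,b$, with coefficients of degree at most one, that makes $\omega$ admissible. It is affine in $\xi$ and has norm $O(\varepsilon^4)$. We fix $C_0$ so that this norm is at most $C_0\varepsilon^4/2$, and we call the resulting rational form $\omega^\xi$.

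We use two transversals,
$$T=\{a=0,\ Z=i\varepsilon^2/2\},\qquad T'=\{b=0,\ Z=-i\varepsilon^2/2\},$$
with coordinates $z=b$ and $a$ respectively. Put $V=\{|z-1|<e^{-\varepsilon}\}\subset T$.

**Proposition 4.** *For small $\varepsilon$, every admissible $\omega$ has a singular point $p$ with $a(p)\ne0$, of complex ratio $\alpha=1+o(1)$, and determines a system on $V$. The germ $f^{-1}$ is the holonomy of a separatrix of $p$, and*
$$\lambda^{-1}=e^{\pm2\pi i\alpha}=1+\varepsilon^2\bigl(J'(2)+o(1)\bigr)$$
*with a fixed sign. Holomorphic families of admissible forms give holomorphic families of systems.*

The proof occupies the rest of this section. The map $g$ goes from $T$ to $T'$ on the first sheet, where it is essentially a logarithm, and returns to $T$ on the second sheet.

All estimates refer to $\varepsilon\to0$ and are uniform in $\xi$ and $\eta$. Domains are described with room to spare. Each estimate holds, with the same proof, on a slightly larger domain, and we use this when applying Cauchy's inequalities.

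### 4.2. Lifting paths

**Lemma 5.** *Let $\Gamma:[0,1]\times D(u_0,r)\to S$ be continuous, piecewise analytic in $\tau\in[0,1]$, and holomorphic in $u$. Suppose $\Gamma^*\omega$ is a non-vanishing multiple of $(1+P)\,du+Q\,d\tau$, where $Q$ is holomorphic in $u$ and*
$$|P|\le\tfrac12,\qquad\int_0^1|Q(\tau,u)|\,d\tau\le\delta<r/16\quad\text{for all }u.$$
*Then the leaf through $(0,u_0)$ reaches $\tau=1$, and the total variation of $u$ along it is at most $8\delta$.*

*Proof.* On $D(u_0,r/2)$, the value $|Q(\tau,u)|$ is at most four times its mean over $D(u_0,r)$. Integrate $|du/d\tau|\le2|Q|$. ∎

A deformation of $\Gamma$ that preserves the hypotheses and the end transversals does not change the holonomy.

Introduce
$$w=\frac{2a}{2-a},\qquad \zeta=-\log(1-b),\qquad\phi=w+\zeta .$$
Then $\omega_0=(1-b)(1-a/2)^2\,d\phi$. The conditions $\Re w\ge0$ and $\Re\zeta\geq0$ mean that $a$ and $b$ lie in $\overline{D(1,1)}$.

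A *model family* is a polygon in the $w$-plane, placed on the leaf $w+\zeta=\phi$ of $\omega_0$. It has a bounded number of vertices, each of the form $c$ or $\phi+c$ with $c$ bounded. Call it *clear* if along it

* $|a|,|b|\le3$ and $\Re(a+b)\ge0$;
* $ab$ avoids the cut, except possibly for $ab=0$ at the ends.

A clear family lifts to the first sheet, and $A$ is bounded along it.

Suppose that $\phi$ is bounded and that the family is clear on a disc whose radius is a fixed multiple of $\varepsilon$. We have $|m|\le\varepsilon^2/2$. So Cauchy's inequality, and (K5) applied to $\Re m$ and $\Im m$, give
$$\partial_\phi m=O(\varepsilon),\qquad\int|\partial_\tau m|\,d\tau=O(\varepsilon^2). \tag{5}$$
Here (K5) applies because $ab$ is analytic in parameters ranging over a compact set, and $m$ is semialgebraic in $(ab,\varepsilon)$.

By (4) and (5), Lemma 5 applies with $u=\phi$. Thus *the holonomy along a clear family changes $u$ by $O(\varepsilon^2)$.*

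The same conclusion holds in two more cases:

* with $u=e^{-\phi}$, including at $u=0$, if all vertices are constant;
* with $u=1/\phi$ near $0$, if all vertices have the form $\phi+c$.

In both cases the family is analytic at $u=0$, and $\omega_0$ is $du$ times a factor bounded above and below.

### 4.3. The first sheet

Put $\nu=(\frac14+10i)\varepsilon$. For $\Re\phi\ge\varepsilon/2$, let $\gamma_\phi$ be the polygon with vertices
$$0,\quad10i\varepsilon,\quad\nu,\quad\phi-\bar\nu,\quad\phi+10i\varepsilon,\quad\phi .$$

*This polygon is clear unless $|\phi+2\pi ij|<20\varepsilon$ for some integer $j\ge1$.* We have $\Re w,\Re\zeta\ge0$ along it, so only the cut must be checked.

* On the first side, $\Re(1/a)=\frac12$. If $ab$ is real, then $ab=2\Re b\geq0.9\varepsilon$. The last side is symmetric.
* On the second side, $|w|\ge10\varepsilon$ and $\Re\zeta\ge\varepsilon/4$, so $|ab|\ge2\varepsilon^2$. The fourth side is symmetric.
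* On the third side, $\Re w,\Re\zeta\ge\varepsilon/4$. So $|ab|\ge2\varepsilon^2$ unless $|w|<10\varepsilon$ and $|\zeta+2\pi ij|<10\varepsilon$ for some $j\in\mathbb Z$. In that case $\Im\phi<0$, hence $\Im\zeta\le-10\varepsilon$ and $j\ge1$.

We have $\Im(ab)>0$ near the start and $\Im(ab)<0$ near the end. So the lifted polygon goes from $z=1-e^{-\phi}\in T$ to $T'$.

Call the discs $D(-2\pi ij,25\varepsilon)$, $j\ge1$, the *holes*. Put $M=1000$ and
$$h=h(\phi)=\frac{2\phi}{2+\phi}.$$
For $\Re\phi>0.6\varepsilon$ and $|\phi|<M$, outside the holes, we obtain a holonomy $G(\phi)=h(\phi+O(\varepsilon^2))\in T'$. More precisely,
$$G(\phi)=h-i\varepsilon^2+O(\varepsilon^2|h|). \tag{6}$$

To prove (6), let $\mu=\dfrac{1-a/4}{(1-b)(1-a/2)^2}$. By (4), along a leaf
$$|d(\phi+\mu Y)|\le C\varepsilon^2(|da|+|db|)+C\varepsilon^4|dY| .$$
The path has length $O(|h|)$ in the $(a,b)$-plane, and $\mu=1+O(|h|)$ along it. Since $Y$ goes from $-i\varepsilon^2/2$ to $i\varepsilon^2/2$, (6) follows.

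Next let $T''=\{w=\varepsilon/4-100i\varepsilon\}$ on the first sheet. Use the coordinate $u=w+\zeta$ on it, with $\zeta$ small. For $25\varepsilon<|\phi+2\pi ij|<60\varepsilon$, we can break the third side of $\gamma_\phi$ at $T''$ without meeting the cut. This gives a factorization
$$G=L_j\circ E. \tag{7}$$
The holonomy $E:T\to T''$ does not depend on $j$. On the rest of the polygon $|w|\ge100\varepsilon$, so that part is clear even in the hole. Hence $L_j$ is defined on the whole set $\{\Re u>0.6\varepsilon,\ |u|<60\varepsilon\}$. There it equals $h(u-2\pi ij+O(\varepsilon^2))$, and it is injective by Cauchy's inequality.

### 4.4. The second sheet

Let $h$ belong to the convex set $\mathcal U=\{\Re h>0.7\varepsilon,\ 3\Re h>|h|^2\}$. Let $b$ run along $\gamma_h$, and put $a=h-b$.

On the first side $\Im(ab)>0$, and on the last side $\Im(ab)<0$. On the other sides $|ab|\ge2\varepsilon^2$, as above. So this path lifts to the second sheet and joins $T'$ to $T$. The estimates (5) hold for $m=Z$. Moreover
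$$A=k\varepsilon/h+O(\varepsilon^2/|h|^2),\qquad Y=ab+O(\varepsilon^2)=O(|h|^2).$$

By (3), Lemma 5 applies with $u=h$, $r=\Re h/6$, and $\delta=O(\varepsilon^2+\varepsilon|h|^2)=O(\varepsilon\Re h)$. The resulting holonomy $B:\mathcal U\to T$ has derivative $1+O(\varepsilon)$, so it is injective.

Integrate (3) along the leaf, using $\int_h^0a(h-a)\,da=-h^3/6$. This gives
$$B(h)=h+i\varepsilon^2-\tfrac k6\varepsilon h^2+O(\varepsilon^2|h|). \tag{8}$$

### 4.5. The saddle

In this subsection we replace $(a,b,Z)$ by $(\varepsilon a,\varepsilon b,\varepsilon^2Z)$. The coordinates $z$ on $T$ and $u$ on $T''$ are not rescaled. The surface becomes $(Z-Y)^2=(ab)^2-1$. On compact subsets of $\{\Re(a+b)>0\}$,
$$\omega/\varepsilon=d\bigl(a+b-\varepsilon Z+\tfrac14\varepsilon^2aZ\bigr)-\varepsilon^2\bigl(\tfrac12Z+A(a+b)\,Y\bigr)da+O(\varepsilon^4). \tag{9}$$
So the foliation converges to the fibration $a+b=W$.

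For $\Re W>\frac12$ and $|W|<70$, let $C_W$ be the part of the fiber above the rectangle
$$0\le\Re a\le\Re W,\qquad|\Im a|\le100 .$$
The two solutions of $ab=1$ lie inside this rectangle, and those of $ab=-1$ lie outside it. So $C_W$ is an annulus for $W\neq2$. The curve $C_2$ consists of two discs meeting at $(1,1,\frac12)$, which is a Morse point of $a+b$.

Each boundary circle of $C_W$ changes sheet at $a=0$ and at $a=W$. Let $\partial_1C_W$ be the one that lies on the first sheet along the top side. It meets $T$ and $T'$. The other circle meets the limit of $T''$.

For real $W\ge2$, the limit polygons of §4.3 and §4.4 pass respectively above and below the segment $[0,W]$. Together they form a loop homotopic to $\partial_1C_W$. Contracting this loop onto the segment between the branch points gives
$$\oint Z\,da=-\oint Y\,da=I(W).$$
By analytic continuation, this holds for all $\Re W>\frac12$.

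Let $g_0(z)$ denote $B\circ G$ for the small determination of $\phi$. Integrating (9) along the leaf, we get
$$g_0(\varepsilon W)=\varepsilon W+\varepsilon^3\bigl(J(W)+o(1)\bigr), \tag{10}$$
locally uniformly on $\Re W>0.7$.

The Morse point perturbs to a singular point $p$ of ratio $\alpha=1+o(1)$. By (K3), its separatrices are close to the two discs of $C_2$. They meet $T$ at a point $z_0$ and $T''$ at a point $z_1$, both of the form $\varepsilon(2+o(1))$. The germ of $g_0$ at $z_0$ is the holonomy of the first separatrix, which we take as the $x$-axis in defining the ratio. With $f=g_0^{-1}$, equation (10) gives the multiplier stated in Proposition 4.

We now continue $E$ into the hole. Put $\ell=\log(z-z_0)$, with $|\Im\ell|<\pi$ on the original domain of $E$. Let $\hat g(\ell)=\ell+o(1)$ be the lift of $g_0$ to this coordinate.

**Lemma 6.** *The map $E$ extends holomorphically to*
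$$\{\ell:\ \Re z>0.8\varepsilon,\ |z|<50\varepsilon,\ |\Im\ell|<2\pi\}.$$
*On this domain $E=z+o(\varepsilon)$, and $E=z_1+\exp\hat E(\ell)$ with $\hat E'=1+o(1)$. For a fixed sign $\sigma$,*
$$\hat E\bigl(\hat g(\ell)+2\pi i\sigma\bigr)=\hat E(\ell)+2\pi i\sigma \tag{11}$$
*whenever both sides are defined.*

*Proof.* The limit of the path defining $E$ joins the two boundary circles of $C_W$. Transport it by isotopy of the annuli. On each compact set of determinations with $W\ne2$, this continues $E$, and the rescaled map converges to the identity. It remains to treat a neighborhood of $W=2$.

Choose coordinates $(x,y)$ on a fixed neighborhood $\{|x|,|y|<2\}$ of $p$, converging to Morse coordinates, in which the separatrices are the axes. The leaves satisfy
$$\frac{d\log x}{d\log y}=-1+o(1).$$
Start at $\log x=0$, $\log y=\theta$, with $|\Im\theta|<-\Re\theta$. Move $\log y$ linearly to $0$. The leaf stays in the chart and ends at $\log x=\mathcal D(\theta)=\theta+o(1)|\theta|$. By Cauchy's inequality, $\mathcal D'=1+o(1)$ on any fixed horizontal half-strip far enough to the left.

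Homotopy classes of paths across an annulus differ by powers of the core loop, so they correspond to the determinations of $\theta$. Hence, in logarithmic coordinates, $E$ is a fixed branch of $\mathcal D$ composed with two regular holonomies along the separatrices. This proves the estimates.

In logarithmic coordinates, the leaf through $(0,\theta)$ also passes through $(-2\pi i\sigma,\hat g(\theta)+2\pi i\sigma)$. Here $\hat g$ is read on $\{x=1\}$, and $\sigma$ depends on the orientation of the loop. Translating this leaf by $(2\pi i\sigma,0)$ gives (11) near $z_0$. The identity theorem gives (11) in general. ∎

Any two points of the domain in Lemma 6 are joined by a path whose length is at most a constant times their distance. Hence
$$\hat E(\ell')-\hat E(\ell)=(1+o(1))(\ell'-\ell).$$

Suppose that two distinct points $\ell,\ell'$, with imaginary parts in $(-\frac{5\pi}4,\frac{5\pi}4)$, give the same value of $E$. Then the values of $\hat E$ differ by exactly $\pm2\pi i$. By (11), after exchanging the two points if necessary,
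$$\ell'=\hat g(\ell)+2\pi i\sigma,\qquad\text{and so}\qquad z'=g_0(z). \tag{12}$$

### 4.6. The saddle-node

We now extend $G$ to unbounded $\phi$.

**Coordinates.** Put $x=1/w$ and $y=1-b$. On the part $\{|x|\le\frac15,\ |y|\le0.9\}$ of the first sheet we have $Y=O(\varepsilon^4)$. So the foliation is generated there by $-x^2\partial_x+y\partial_y+O(\varepsilon^4)$. By admissibility, the error has zero 1-jet at the origin.

By (K3) there is an invariant curve $x=O(\varepsilon^4)$. Move it to $x=0$. Then $\dot x=x\,l(y)+O(x^2)$ with $l(0)=0$. Multiplying $x$ by $\exp\bigl(-\int_0^y l\,dy/\dot y|_{x=0}\bigr)$ removes $l$. We obtain a coordinate $1/\tilde w=1/w+O(\varepsilon^4)$ in which the leaves satisfy
$$\frac{dy}{d\tilde w}=y+\rho(1/\tilde w,y),\qquad\rho=O(\varepsilon^4),\qquad\rho(0,0)=0,$$
for $|\tilde w|\ge10$ and $|y|\le0.8$.

Let $\Pi_\pm=\{\Re\tilde w\pm\Im\tilde w>20\}$. On $\Pi_+\cup\Pi_-$, consider the equation
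$$c(\tilde w)=-\int_0^\infty e^{-\tau}\rho\Bigl(\frac1{\tilde w+\tau},c(\tilde w+\tau)\Bigr)d\tau .$$
The right side is a contraction for the norm $\sup|\tilde wc(\tilde w)|$. Its fixed point is a leaf $y=c(\tilde w)=O(\varepsilon^4/|\tilde w|)$.

Put $y-c(\tilde w)=e^{-\tilde\zeta}$. For $\Re\tilde\zeta>1$ the leaves satisfy
$$\frac{d\tilde w}{d\tilde\zeta}=-1+\Psi,\qquad\Psi=\Psi_0(\tilde\zeta)+O(\varepsilon^4/|\tilde w|),\qquad\Psi_0=O(\varepsilon^4).$$

**Passage.** Put $w_\pm=-3\pm40i$ and
$$\Sigma_\pm=\{\Re\phi>0,\ |\phi|>M/2,\ \pm\Im\phi>-\tfrac12\Re\phi\}.$$
For $\phi\in\Sigma_\pm$, start at $(\tilde w,\tilde\zeta)=(w_\pm,\phi-w_\pm)$ and move $\tilde\zeta$ linearly to $2$.

Then $\tilde w$ follows the segment $[w_\pm,\phi-2]$ with relative error $O(\varepsilon^4)$. Its distance to $\partial\Pi_\pm$ therefore stays above a constant times $|\tilde w|$. By Cauchy's inequality, $\partial_{\tilde w}\Psi=O(\varepsilon^4/|\tilde w|^2)$ along the path.

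By the variational equation, the derivative of the final value of $\tilde w$ with respect to $\phi$ is
$$(1-\Psi|_{\rm start})\exp\int\partial_{\tilde w}\Psi\,d\tilde\zeta=1+O(\varepsilon^4).$$
Continuing to the transversal $\{y=e^{-2}\}$ changes $\tilde w$ by $O(\varepsilon^4/|\phi|)$. Let $K_\pm(\phi)$ be the value of $\tilde w+2$ there. Then $K_\pm=\phi\,(1+O(\varepsilon^4))$ and $K_\pm'=1+O(\varepsilon^4)$. Hence $K_\pm$ is injective on $\Sigma_\pm$.

**Exit.** Let $\zeta$ run along the polygon $2,\ \bar\nu,\ -10i\varepsilon,\ 0$. This model family is clear for $|1/\phi|<1/20$. It gives an injective holonomy from $\{y=e^{-2},\ |1/\phi|<1/40\}$ to $T'$. Composing with $K_\pm$, we obtain injective maps
$$\Theta_\pm:\Sigma_\pm\to T',\qquad\Theta_\pm=h+O(\varepsilon^2).$$

**Entry.** Consider the constant polygons with vertices $0,\ 10i\varepsilon,\ \nu,\ \varepsilon/4\pm40i,\ w_\pm$. As in §4.3, they are clear for $|e^{-\phi}|\le e^{-\varepsilon/2}$, with one exception. The lower polygon may fail to be clear when $\phi$ is within $20\varepsilon$ of $2\pi i\mathbb Z$. Around those points it factors through $E$ exactly as in (7).

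These polygons give holonomies from $T$ to $\{\tilde w=w_\pm\}$ that change $e^{-\phi}$ by $O(\varepsilon^2)$. Let $v=1+O(\varepsilon^2)$ be the point of $T$ sent to the leaf $y=c(\tilde w)$. It does not depend on the sign. Indeed, once extended in $\Pi_\pm$ to $w=30$, the two polygons are homotopic through clear polygons on the leaf $b=1$.

From now on we parametrize the universal covering of $T\setminus\{v\}$ by
$$z=\mathrm{pr}(\phi)=v(1-e^{-\phi}).$$
For $|\phi|<M$ this changes $\phi$ by $O(\varepsilon^2|h|)$, so the earlier estimates remain valid. The entry holonomy sends $\mathrm{pr}(\phi)$ to the point with $\tilde w+\tilde\zeta=\phi+O(\varepsilon^2)$. Near $v$ this follows from Cauchy's inequality for its derivative.

Define $G$ on $\Sigma_\pm$ as the entry holonomy followed by $\Theta_\pm$. Near the real point $\phi=3M/4$, the corresponding model path is homotopic to $\gamma_\phi$ through clear polygons. To see this, straighten its middle part inside
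$$\bigl(\{\Re w\ge\varepsilon/4\}\cup\Pi_\pm\bigr)\cap\{\Re w\le\Re\phi-\varepsilon/4\}.$$
By the identity theorem, the three definitions of $G$ agree on their overlaps.

To summarize, $G$ is defined for $\Re\phi>0.6\varepsilon$ outside the holes, and (6) and (7) hold throughout. Moreover
$$G(\phi)=\Theta(\phi+O(\varepsilon^2)),\qquad L_j(u)=\Theta(u-2\pi ij+O(\varepsilon^2)), \tag{13}$$
where $\Theta$ is the injective map $h$ on $|\phi|<M$, or $\Theta_\pm$ on $\Sigma_\pm$. The error terms are holomorphic, and every $L_j$ is injective.

### 4.7. The system

Let $N=V\cap\{|z|<40\varepsilon\}$, and let $N_j$ be the component of $\mathrm{pr}^{-1}(N)$ near $-2\pi ij$. Form $\mathcal Q$ from $\mathrm{pr}^{-1}(V)$ by replacing each $N_j$, $j\ge1$, with a copy $N_j^\sharp$ of
$$\{\ell:\ z_0+e^\ell\in N,\ |\Im\ell|<5\pi/4\}.$$
This surface covers each point of $N\cap\{|z|>3\varepsilon\}$ exactly once, so the replacement makes sense. Each $q\in\mathcal Q$ has an underlying value of $\phi$, and hence of $h$.

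Define $G=L_j\circ E$ on $N_j^\sharp$. Since $\Re h\ge\max(0.9\varepsilon,|h|^2/2)$, the image of $G$ lies in $\mathcal U$. Put $g=B\circ G$. It is locally a holonomy, so it is locally injective. By (6) and (8),
$$g=h-\tfrac k6\varepsilon h^2+O(\varepsilon^2|h|). \tag{14}$$
On the sets $N_j^\sharp$, where $|h|>1$, the error in (14) is to be read as $o(\varepsilon)$. This does not affect the next argument.

**The inclusion $g(\mathcal Q)\subset V$.** Put $\delta=1-|h-1|^2$. Since $g-h=O(\varepsilon)$, we may assume $\delta=O(\varepsilon)$. We have the identities
$$\delta=\tfrac12(4-2\delta-|h|^2)\,\Re\phi,\qquad h^2(\bar h-1)=|h|^2-h\delta .$$
Also $\Re\phi\ge\varepsilon-O(\varepsilon^2|h|)$, because $\mathrm{pr}(\phi)\in V$. The first identity then gives
$$\delta\ge1-e^{-2\varepsilon}-\tfrac12\varepsilon|h|^2-O(\varepsilon^2|h|).$$
The second identity and (14) give
$$1-|g-1|^2\ \ge\ 1-e^{-2\varepsilon}+\Bigl(\frac{\Re k}3-\frac12\Bigr)\varepsilon|h|^2-O(\varepsilon^2|h|).$$
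By (2), the coefficient in parentheses is at least $\frac1{12}$. So $g\in V$ when $|h|\ge C\varepsilon$, for a large constant $C$.

When $|h|\le C\varepsilon$, use (10). It gives
$$|g-1|^2-|z-1|^2=-2\varepsilon^3\bigl(\Re J(z/\varepsilon)+o(1)\bigr).$$
By (2), this is negative when $z/\varepsilon$ is near the line $\Re W=1$. All other such $z$ lie at distance at least a constant times $\varepsilon$ from $\partial V$, and they move by $O(\varepsilon^3)$. This proves the inclusion.

**Property (S1).** If $g(q)\in N$, then $\phi=O(\varepsilon)$ by (14). In that range $g=g_0\circ\mathrm{pr}$, and $g_0$ is injective. So a point $z\in N$ has no successor other than $g_0^{-1}(z)$. This gives (S1).

**Property (S2).** Suppose $g(q)=g(q')$ with $q\ne q'$. Then $G(q)=G(q')$, because $B$ is injective.

By (14), either $|\phi|,|\phi'|<M$ or $|\phi|,|\phi'|>M/2$. In the second case, the injectivity of the exit map and the estimate for $K_\pm$ give $\phi'/\phi=1+o(1)$. So both points lie in the same $\Sigma_\pm$. In either case, (13) and Lemma 6 give $\phi-\phi'=o(\varepsilon)$.

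If $\phi$ were at distance at least $30\varepsilon$ from the centers of all the holes, (13) and Cauchy's inequality would give $q=q'$. So $q$ and $q'$ lie in the same $N_j^\sharp$, and they have the same value of $E$. By (12) we may assume $\mathrm{pr}(q')=g_0(\mathrm{pr}(q))$. Since $\mathrm{pr}(q')\in N$, its only successor is $\mathrm{pr}(q)$. This gives (S2).

**Property (S3).** Every simply connected domain in $V\setminus\{v\}$ lifts to $\mathrm{pr}^{-1}(V)$. On $D(x,|x-z_0|/10)$, the argument of $z-z_0$ differs from its value at $x$ by less than $\pi/8$. So every $q$ with $\mathrm{pr}(q)\neq z_0$ is good, except possibly the points $\ell\in N_j^\sharp$ with $|\Im\ell|\ge9\pi/8$.

Take such a point, and assume that its projection $x$ has a successor.

* If $\sigma\Im\ell<0$, put $\ell'=\hat g(\ell)+2\pi i\sigma$. This point lies over $g_0(x)\in N$.
* If $\sigma\Im\ell>0$, define $\ell'$ by $\hat g(\ell')+2\pi i\sigma=\ell$. This point lies over $g_0^{-1}(x)$, which is the successor of $x$ and so belongs to $N$.

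In both cases $|\Im\ell'|\le7\pi/8+o(1)$, so $\ell'$ is a good point of $N_j^\sharp$. By (11) it has the same image under $g$ as $\ell$. This gives (S3).

Finally, the holonomies, the separatrices and the leaf $y=c(\tilde w)$ depend holomorphically on $\omega$, and $\mathcal Q$ is defined by open conditions. So holomorphic families of admissible forms give holomorphic families of systems. Proposition 4 is proved. ∎

## 5. Proof of Theorem B

By Proposition 4, the ratio of $\omega^\xi$ at $p$ is
$$\alpha(\xi)=1+\varepsilon^2(c\,\xi+o(1)),\qquad c\ne0 .$$
Fix $\varepsilon$ small. By Rouché's theorem, $\alpha(\xi)$ takes every value near $1$.

The functions $(a,Z)$ are local coordinates at $p$, and $b=(Z+\varepsilon^4/(4Z))/a$. In these coordinates $\omega^\xi$ is rational and affine in $\xi$, with denominators that do not vanish at $p$. Clearing denominators gives a pencil $X_\xi$ of polynomial vector fields.

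By Brjuno's theorem, it remains to treat $\omega=\omega^\xi$ when $\alpha=\alpha(\xi)$ is non-Brjuno. Suppose that $\omega$ is linearizable at $p$.

**A two-parameter family.** Choose a polynomial map $\chi:\mathbb C^3\to\mathbb C^2$ with two properties:

* its 1-jet at $p_*$ is zero;
* it restricts to coordinates $(x,y)$ on $(S,p)$ in which $\omega=x\,dy+\alpha y\,dx+\cdots$.

By (K1) there is a non-linearizable germ $\beta=x\,dy+\alpha y\,dx+\cdots$. After a homothety and multiplication by a constant, we may assume that $\beta$ is holomorphic near $\chi(\overline{\mathbb B})$. The forms
$$\omega_{s,t}=\omega+t\,\chi^*\beta+(1+t)s\,\chi^*(y\,dx)$$
are admissible for $|s|,|t|<t_0$, if $t_0$ is small. Their ratio at $p$ is $\alpha+s$.

For small $\tau$, choose $s=s(\tau)$ holomorphically so that the multiplier of the system is $(1-\tau)\lambda$, where $\lambda$ is the multiplier for $\omega$. Call the corresponding germ $f_{\tau,t}$, and translate its fixed point to $0$.

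**Linearizability persists.** By (K2), $f_{0,0}$ is linearizable. In its linearizing coordinate,
$$f_{\tau,0}(u)=(1-\tau)\lambda u+O(\tau u^2).$$
So there is $r>0$ such that, for all small $\tau>0$, the map $f_{\tau,0}$ is injective on $|u|\le 4r$ and satisfies $|f_{\tau,0}(u)|\le(1-\tau/2)|u|$ there. For $t$ in a neighborhood of $0$ that depends on $\tau$, the same holds for $f_{\tau,t}$, with $\tau/4$ in place of $\tau/2$.

The Koenigs coordinate of $f_{\tau,t}$ is then injective on $|u|<4r$. By Koebe's one-quarter theorem, $R(\tau,t)\ge r$ for $t$ near $0$. Lemmas 2 and 3 now give
$$|\psi_n(\tau,t)|\le2\,(4/r^3)^n\qquad\text{for }|t|\le t_0/2,$$
uniformly in small $\tau>0$.

Since $\lambda$ is not a root of unity, each $\psi_n$ is continuous at $\tau=0$. Hence $f_{0,t}$ is linearizable for $|t|\le t_0/2$. By (K2), so is the germ $(\omega+t\beta)/(1+t)$.

The affine line of germs through $\omega$ and $\beta$ therefore contains an open set of linearizable saddles. By Lemma 1, $\beta$ is linearizable. This is a contradiction. ∎

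## 6. Proof of Theorem A

By Lemma 1, it suffices to find $d$ such that $\mathcal P_d(\alpha)$ contains a non-linearizable element for every non-Brjuno $\alpha$. Theorem B gives such a degree $d_0$ for all $\alpha$ in an open interval around $1$.

**Ratios in $[1,2]$.** Let $X\in\mathcal P_{d_0}(\alpha)$ be non-linearizable. For positive integers $m,n$, substitute
$$x=\tilde x^{m}\tilde y^{2n},\qquad y=\tilde x^{2m}\tilde y^{n}.$$
Write $X$ in the basis $x\partial_x,\ y\partial_y$. Every non-constant Laurent monomial in its coefficients becomes a non-constant monomial with non-negative exponents. So, up to a constant factor, the pull-back of $X$ is a polynomial saddle tangent to both axes. Its degree is bounded in terms of $d_0,m,n$, and its ratio is
$$\tilde\alpha=\frac mn\cdot\frac{\alpha+2}{2\alpha+1}.$$

The substitution preserves $dx\wedge dy/(xy)$ up to a constant. So the solution $\tilde F$ of (1) for the new field is $\tilde x\tilde y$ times the pull-back of $F/(xy)$. It has the same coefficients as $F$, and the degrees of corresponding monomials grow by at most a constant factor. Since $F$ diverges, so does $\tilde F$, and the new saddle is non-linearizable.

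The Brjuno condition is invariant under $\mathrm{PGL}_2(\mathbb Q)$. This is immediate from its equivalent form [Br]
$$\sum_l2^{-l}\log\frac1{\Omega(2^l)}<\infty,\qquad\Omega(N)=\min\{|i-\alpha j|:\ i,j\in\mathbb Z,\ 0<|i|+|j|\le N\}.$$
As $(m,n)$ varies, the open intervals of values of $\tilde\alpha$ cover $[1,2]$. Finitely many of them suffice. We obtain a degree $d_1$ that works for every non-Brjuno ratio in $[1,2]$, with examples tangent to both axes.

**Ratios greater than $2$.** Write $\alpha=\alpha_0+N$ with $\alpha_0\in(1,2)$ and $N$ a positive integer. Take a non-linearizable field $X=xP\,\partial_x+yQ\,\partial_y\in\mathcal P_{d_1}(\alpha_0)$. For $c\neq0$, the field
$$X_c=(1-x/c)X-NP\,y\partial_y$$
belongs to $\mathcal P_{d_1+1}(\alpha)$. Its leaves satisfy
$$x\frac{dy}{dx}=y\Bigl(\frac QP+\frac{Nc}{x-c}\Bigr).$$

Choose $r$ so that $P(x,0)\ne0$ for $|x|\le r$. Let $f_c$ be the holonomy of this equation along the circle $|x|=r$ in $\{y=0\}$. It is holomorphic in $c$ for $|c|<r$ and has constant multiplier. By (K2), $f_0$ is not linearizable.

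For $c\ne0$, the substitution $y=(x-c)^Ny_1$ removes the singularity at $x=c$. So the holonomy around $x=c$ is trivial, and $f_c$ is the holonomy of the saddle $X_c$.

Suppose all elements of $\mathcal P_{d_1+1}(\alpha)$ were linearizable. By Lemma 1, the normalized linearization of $f_c$ would be holomorphic in $(c,y)$ near $\{|c|=r/2\}\times\{0\}$. Its $j$-th coefficient would then be bounded by $C^j$ on that circle. This coefficient is holomorphic for $|c|<r$, so the same bound would hold at $c=0$. Then $f_0$ would be linearizable, a contradiction.

**Ratios less than $1$.** Exchanging $x$ and $y$ replaces $\alpha$ by $1/\alpha$.

Theorem A therefore holds with $d=d_1+1$. ∎
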